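\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\na}{\mathrm{na}}
\newcommand{\MA}{\mathrm{MA}^{\na}}
\newcommand{\QM}{\mathrm{QM}}
\newcommand{\CPSH}{\mathrm{CPSH}}
\newcommand{\ret}{\mathrm{ret}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ord}{\mathrm{ord}}

\begin{document}
\title[Non-Archimedean Calabi--Yau potentials]{Non-Archimedean Calabi--Yau Potentials on All Affine Log Calabi--Yau Varieties}
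\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every affine log Calabi--Yau variety has a non-Archimedean Calabi--Yau potential, whatever its dual complex and the classes of its boundary components. The potential can be chosen homogeneous. On a smooth variety it can instead be chosen to be an exhaustion, and then the Lebesgue measure may be replaced by any skeletal measure of infinite mass. Both properties can be achieved together when the dual complex is a simplex and the boundary components are nef and big. We show that they cannot be achieved together on the complement of a quartic surface with a double line.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a normal complex affine variety of dimension $n$. We call $X$ \emph{log Calabi--Yau} if its smooth locus carries a nowhere vanishing $n$-form whose poles, on a log resolution of a projective closure, are simple and lie at infinity. The basic example is the complement of a log canonical anticanonical divisor $D$ in a Fano manifold $\bar X$.

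Suppose that $D$ has simple normal crossings. Complete Ricci-flat metrics on $\bar X\setminus D$ were found in \cite{TY90} for smooth $D$, and in \cite{CL24} for two proportional components. Their potentials are modeled on a homogeneous convex function, the generalized Calabi ansatz, which was constructed for any number $d<n$ of proportional components in \cite{CTY24}. Li and Liu \cite{LL26} have recently obtained complete metrics for $d<n$ ample components.

The problem has a non-Archimedean version on the Berkovich analytification $X^\na$ over the trivially valued field $\C$. The volume form is replaced by the Lebesgue measure $\mu^\na$ on the essential skeleton, which is the cone over the dual complex of the polar divisor. Following Wang \cite{Wan25}, a \emph{non-Archimedean Calabi--Yau potential} is a continuous plurisubharmonic (psh) function $\psi$ on $X^\na$ with
\[
\MA(\psi)=\mu^\na .
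\]
As $\mu^\na$ has infinite mass, the projective results of \cite{BFJ15,BJ22} do not apply directly. Wang proved that a potential exists when $\bar X$ is Fano, the dual complex of $D$ is a simplex, and all components of $D$ are proportional to $-K_{\bar X}$ \cite[Theorem A and \S2.1]{Wan25}. That potential is the generalized Calabi ansatz, read as a function on $X^\na$.

Our main result removes all of these hypotheses and allows more general measures. Let $X\subseteq\mathbf A^N$ be any affine variety. Take a projective resolution $Y_0$ of its closure in $\PP^N$ which is an isomorphism over the smooth locus of $X$, and on which the hyperplane at infinity pulls back to a divisor with SNC support $D_0$. A nonzero Radon measure on $X^\na$ is \emph{skeletal} if it is supported on the cone complex $\Sigma_0=\QM(Y_0,D_0)$ of quasimonomial valuations, for some such $Y_0$. A measure $\mu$ is \emph{homogeneous of degree $d$} if $\mu(rE)=r^d\mu(E)$ for $r>0$, where $r$ acts by scaling valuations. The measure $\mu^\na$ is skeletal, and homogeneous of degree equal to the dimension $d$ of the essential skeleton. We leave aside the elementary cases $n=1$ and $d=0$.

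\begin{alphthm}\label{thm:A}
Let $X$ be an affine variety of dimension $n\ge2$, and let $\mu$ be a skeletal measure on $X^\na$.
\begin{enumerate}[label=(\roman*)]
\item If $X$ is smooth and $\mu$ has infinite mass, then $\mu=\MA(\psi)$ for a continuous psh exhaustion function $\psi$.
\item If $\mu$ is homogeneous of degree $d>0$, then $\mu=\MA(\psi)$ for a continuous psh function $\psi\geq0$ that is homogeneous of degree $(n+d)/n$. Here $X$ may be singular.
\end{enumerate}
In particular, every affine log Calabi--Yau variety has a non-Archimedean Calabi--Yau potential.
\end{alphthm}

Wang's potential is at once homogeneous and an exhaustion, while each part of Theorem~\ref{thm:A} provides only one of these properties. We obtain both under a hypothesis much weaker than proportionality.

\begin{alphthm}\label{thm:B}
Let $\bar X$ be a smooth projective variety of dimension $n$. Let $D=D_1+\dots+D_d$, with $d<n$, be an SNC divisor which is the support of an effective ample divisor and whose dual complex is the standard simplex. Assume that each $D_i$ is nef and big. Then the Lebesgue measure on $\QM(\bar X,D)=\R^d_{\ge0}$ is the Monge--Amp\`ere measure of a continuous psh exhaustion of $(\bar X\setminus D)^\na$ that is homogeneous of degree $(n+d)/n$.
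\end{alphthm}

It is natural to ask whether a homogeneous exhaustion always exists. The answer is no, even for Fano pairs whose dual complex is a segment. Call $\psi$ \emph{superlinear} if $\psi(v)/v(D)\to\infty$ as $v$ leaves the compact subsets of $X^\na$. A homogeneous exhaustion of degree greater than one is superlinear.

\begin{alphthm}\label{thm:C}
Let $\bar X$ be the blowup of $\PP^3$ along a line, $D_2$ the exceptional divisor, and $D_1$ the strict transform of a general quartic surface that is double along the line. Then $\bar X$ is Fano, $D=D_1+D_2$ is an SNC anticanonical divisor whose dual complex is a segment, and $X=\bar X\setminus D$ has no superlinear non-Archimedean Calabi--Yau potential.
\end{alphthm}

The idea behind Theorem~\ref{thm:A} is to use the freedom in the growth of $\psi$ away from the skeleton. A general regular function $\phi$ is proper on the skeleton. If a regular function has small degree along the fibers of $\phi$, then by the Izumi-type theorem of \cite{BFJ16} it oscillates little on the level sets of $|\phi|$ in the skeleton. Potentials built from such functions obey a Harnack inequality, which supplies the missing compactness. For (i) we apply this to solutions of projective problems. For (ii) we maximize a product of two volumes, and for Theorem~\ref{thm:B} we find a saddle point of the same product.

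This product is a non-Archimedean form of the functional used for the $L_p$ Minkowski problem \cite{CW06}, and for homogeneous optimal transport between cones in \cite{CTY24,CFT25,CFT26}. The min-max strategy in Theorem~\ref{thm:B} follows \cite{CTY24,CFT26}. For ample components on a Fano manifold, the real transport problem underlying Theorem~\ref{thm:B} is solved in \cite{LL26}, using a detailed description of the linear systems on the strata. We need no such description, because we differentiate volumes of divisors as in \cite{BFJ09}; see \cite{RW26} for a related method on projective varieties. The example in Theorem~\ref{thm:C} is suggested by the planar cones without homogeneous transport maps in \cite{CT25}, but our argument also excludes non-homogeneous solutions.

\subsection*{Organization}
We collect facts from pluripotential theory in \S\ref{sec:prelim} and prove Theorem~\ref{thm:A}(i) in \S\ref{sec:exh}. In \S\ref{sec:hom} we set up the variational problem. Theorems~\ref{thm:A}(ii), \ref{thm:B} and \ref{thm:C} are proved in \S\ref{sec:Aii}, \S\ref{sec:B} and \S\ref{sec:C}. We close with some remarks in \S\ref{sec:rem}.

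\subsection*{Notation}
\begin{itemize}
\item Varieties are integral. Points of $X^\na$ are semivaluations $v$, with $\log|f|(v)=-v(f)$. The trivial valuation is $v_0$.
\item For a $\Q$-Cartier divisor $G$ on a compactification, $\rho_G$ is the function $v\mapsto v(G)$.
\item We normalize $\MA$ so that a psh metric on an ample line bundle $L$ has mass $L^n$. Since $\MA(c\psi)=c^n\MA(\psi)$, normalizing constants do not affect the theorems.
\end{itemize}

\section{Interlude I: psh functions on affine varieties}\label{sec:prelim}

In this section $X$ is smooth and affine of dimension $n\geq 2$.

\subsection{Skeletons}
A smooth projective compactification $Y$ of $X$ is \emph{good} if $B=Y\setminus X$ is an SNC divisor and is the support of an effective ample divisor $A$. Then $\rho_A$ is an exhaustion of $X^\na$. For $G$ supported on $B$, we identify $H^0(Y,G)$ with the space of $f\in\cO(X)$ such that $\log|f|\le\rho_G$. We use the following standard facts; see \cite[\S4]{JM12} for the skeletons and retractions.
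\begin{enumerate}[label=(S\arabic*)]
\item For $0\neq f\in\cO(X)$, the function $\log|f|$ is convex and piecewise linear on each cone of $\QM(Y,B)$. The retraction $\ret\colon X^\na\to\QM(Y,B)$ satisfies $\log|f|\le\log|f|\circ\ret$, and $\rho_G\circ\ret=\rho_G$ for $G$ supported on $B$.
\item Every compactification is dominated by a good one, and skeletons grow under pullback of SNC divisors.
\item Projective toroidal modifications of $(Y,B)$ are good when smooth. They subdivide $\QM(Y,B)$, and can be chosen to refine any given rational subdivision. Consequently, if $G\geq0$ is supported on $B$ and $\rho_G>0$ away from $v_0$ on a closed subcone $\Sigma_0\subseteq\QM(Y,B)$, then $\Sigma_0\subseteq\QM(Y,\mathrm{Supp}\,G)$ after such a modification.
\end{enumerate}

\subsection{The Monge--Amp\`ere operator}
We use the sheaf $\CPSH$ of continuous psh functions and the operator $\MA$ of \cite{CLD25}, as recalled in \cite[\S4]{Wan25}; they are also defined on singular varieties. The sheaf is stable under sums, maxima and locally uniform limits. The operator is local, and continuous under locally uniform limits. It agrees with the operator of the global theory \cite[\S8.1]{BE21}.

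An \emph{elementary function} is a function $\ell=\theta+c$, where $\theta=a\log|f|$ with $a\in\Q_{>0}$, $0\ne f\in\cO(X)$ and $c\in\R$. A finite-valued maximum of finitely many elementary functions is psh. If $G$ is semiample and supported on $B$, then $\rho_G$ is such a maximum.

Let $L$ be an ample divisor supported on $B$. We call $\ell$ \emph{$L$-admissible} if $\theta\le\rho_L$. Let $\cP(L)$ be the set of functions $\psi$ such that $\psi-\rho_L$ extends to a continuous $L$-psh function on $Y^\na$. Each $\psi\in\cP(L)$ is a uniform limit of finite maxima of $L$-admissible functions. It satisfies $\psi\le\rho_L+\psi(v_0)$, and $\MA(\psi)$ has mass $L^n$ on $X^\na$.

\begin{theorem}[\cite{BJ22}, Theorems A and C, \S5, \S12, Appendix A; \cite{BGM22}, Theorem B]\label{thm:BJ}\hfill
\begin{enumerate}[label=(\alph*)]
\item Every measure of mass $L^n$ with compact support in the skeleton of an SNC pair over $Y$ equals $\MA(\psi)$ for some $\psi\in\cP(L)$.
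\item (Domination.) Suppose that $\psi\in\cP(L)$ and that $\MA(\psi)$ has compact support in $X^\na$. An $L$-admissible function which is at most $\psi$ on this support is at most $\psi$ everywhere.
\item If $g$ is continuous on $Y^\na$, the supremum of the $L$-admissible functions below $\rho_L+g$ lies in $\cP(L)$. Its Monge--Amp\`ere measure is carried by the set where it equals $\rho_L+g$.
\item The $L$-admissible functions are equicontinuous on compact subsets of $\QM(Y,B)$.
\end{enumerate}
\end{theorem}

Write $P_L\psi$ for the supremum of the $L$-admissible functions below $\psi$.

\begin{lemma}\label{lem:contact}
Let $\psi\in\CPSH(X^\na)$, and suppose that $\psi-\rho_L$ extends to a continuous map $Y^\na\to(-\infty,+\infty]$. Then $P_L\psi\in\cP(L)$ and $\MA(P_L\psi)\le\mathbf 1_{\{P_L\psi=\psi\}}\MA(\psi)$.
\end{lemma}

\begin{proof}
Truncating $\psi-\rho_L$ at a level above $\psi(v_0)$ changes neither the envelope nor the contact set, so Theorem~\ref{thm:BJ}(c) applies. Let $K\subset X^\na$ be a compact subset of the contact set. The function $\max(P_L\psi+\epsilon,\psi)$ equals $P_L\psi+\epsilon$ near $K$, and tends uniformly to $\psi$ as $\epsilon\to0$. Hence $\MA(\psi)(K)\ge\MA(P_L\psi)(K)$.
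\end{proof}

The next lemma is needed only for Theorem~\ref{thm:C}.

\begin{lemma}\label{lem:global}
If $\psi\in\CPSH(X^\na)$ and $\psi-\rho_L$ is constant outside a compact set, then $\psi\in\cP(L)$.
\end{lemma}

\begin{proof}
Let $v$ be divisorial, and choose $\psi'\in\cP(L)$ with $\MA(\psi')=L^n\delta_v$. The function $\psi_\epsilon=(1-\epsilon)\psi+\epsilon\psi'$ defines a continuous, locally psh metric on $L$. By the Stokes formula \cite{CLD25}, $\MA(\psi_\epsilon)$ has mass $L^n$. By Lemma~\ref{lem:contact} it therefore equals $\MA(P_L\psi_\epsilon)$ and is carried by the contact set. As $\MA(\psi_\epsilon)\ge\epsilon^nL^n\delta_v$, we get $P_L\psi_\epsilon(v)=\psi_\epsilon(v)$. Letting $\epsilon\to0$ gives $P_L\psi(v)=\psi(v)$, and divisorial points are dense.
\end{proof}

\subsection{A relative Izumi estimate}
Suppose that $\phi\in\cO(X)$ extends to a surjective morphism $Y\to\PP^1$ with connected fibers. Put $F=\phi^*(\infty)$ and $t=\rho_F=\max(\log|\phi|,0)$.

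\begin{lemma}\label{lem:izumi}
There is $C=C(Y,\phi,L)>0$ with the following property. Let $\theta=a\log|f|$ satisfy $\theta\le\rho_L+st$ on $X^\na$, with $s\in\R$ as small as possible. Then $s\ge-C$, and
\[
\theta\ge\rho_L+(s-C)t\quad\text{on }\QM(Y,F).
\]
\end{lemma}

\begin{proof}
The divisor $L+sF$ is pseudoeffective, so $s\ge-L^n/(L^{n-1}\cdot F)$. The base change of $Y$ to $\C[\![\phi^{-1}]\!]$ is an SNC model of a smooth connected projective variety. Its dual complex is the connected set $\QM(Y,F)\cap\{t=1\}$. There $\theta-\rho_L$ is the restriction of a $c_1(L)$-psh model function, namely $\max(\theta-\rho_L,-M)$ for large $M$. By \cite[Theorem 6.1]{BFJ16}, such functions are convex and uniformly Lipschitz on each face. The maximum of $\theta-\rho_L$ over the vertices is $s$. The estimate follows on $\{t=1\}$, and then by homogeneity.
\end{proof}

\section{Non-Archimedean Calabi--Yau exhaustions}\label{sec:exh}

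We prove Theorem~\ref{thm:A}(i). In Step 1 we solve projective problems whose polarization grows only in the direction of a pencil. Steps 2 and 3 bound the solutions from above and below, and Step 4 passes to the limit.

\subsection*{Step 1: The approximate solutions}
Let $\phi$ be the restriction to $X$ of a general affine function on $\mathbf A^N$. Its zero divisor on $Y_0$ contains no stratum of $D_0$, so $\log|\phi|>0$ on $\Sigma_0\setminus\{v_0\}$. Its general fiber is irreducible by Bertini's theorem. By (S2) and (S3), there is a good compactification $Y$ on which $\phi$ is a morphism and such that $\mu$ is supported on $\Sigma=\QM(Y,F)$. The function $t$ is proper on $\Sigma$.

Fix an effective ample divisor $L$ with support $B$, and let $C$ be as in Lemma~\ref{lem:izumi}. For integers $k\geq0$ the divisor $L_k=L+kF$ is ample, and $V_k=L_k^n$ increases to infinity. Since $\mu$ has infinite mass, there are compactly supported measures $\mu_k\le\mu$ of mass $V_k$ which agree with $\mu$ on $\{t<T_k\}$, where $T_k\to\infty$. Choose $\psi_k\in\cP(L_k)$ with $\MA(\psi_k)=\mu_k$ and $\psi_k(v_0)=0$. Put $\chi_k=\psi_k-\rho_L$.

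To each $L_k$-admissible function $\ell=\theta+c\le\psi_k$ we attach its \emph{slope} $s\in[-C,k]$ from Lemma~\ref{lem:izumi}. Note that $c\le0$. Let $E_k(T)$ be the supremum of $c+sT$ over all these $\ell$. The function $E_k$ is convex on $[0,\infty)$, with $E_k(0)=0$ and $E_k(T)\ge-CT$. By Lemma~\ref{lem:izumi},
\begin{equation}\label{eq:sandwich}
\chi_k\le E_k(t)\ \text{ on }X^\na,\qquad \chi_k\ge E_k(t)-Ct\ge-2Ct\ \text{ on }\Sigma .
\end{equation}
For $j\le k$, put $\chi_{k,j}=P_{L_j}\psi_k-\rho_L$. This is the supremum of $\ell-\rho_L$ over those $\ell$ of slope at most $j$, so $\chi_{k,j}\le jt$. By Lemma~\ref{lem:contact}, $\MA(P_{L_j}\psi_k)$ has mass $V_j$, is bounded by $\mu$, and is carried by $\{\chi_{k,j}=\chi_k\}$.

\subsection*{Step 2: The upper bound}
Given $T>0$, choose $j$ with $V_j>\mu\{t\le T\}$. For $k\ge j$ there is then a point $v\in\Sigma$ with $t(v)>T$ and $\chi_k(v)=\chi_{k,j}(v)\le jt(v)$. By \eqref{eq:sandwich}, $E_k(t(v))\le(j+C)t(v)$. Convexity gives
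\begin{equation}\label{eq:upper}
E_k(T)\le(j+C)T\quad\text{for all }k\geq j.
\end{equation}

\subsection*{Step 3: The lower bound}
Given $j\ge0$, choose an integer $j'\ge2j+2C+1$, and then $T>0$ with $\mu\{t<T\}>V_{j'}$. We claim that $E_k(2T)>2jT$ whenever $T_k\ge T$. For such $k$ we have $k>j'$.

Suppose that the claim fails. If $\ell\le\psi_k$ has slope $s>j'$, then on $\{t\le T\}$
\[
\ell-\rho_L\le c+sT\le(2j-s)T\le-(2C+1)T .
\]
Thus $\chi_k=\chi_{k,j'}$ on the open set $\{t<T,\ \chi_k>-(2C+1)T\}$. This set contains $\Sigma\cap\{t<T\}$ by \eqref{eq:sandwich}. By locality $\mu\{t<T\}\le V_{j'}$, a contradiction.

The claim, the convexity of $E_k$ and \eqref{eq:sandwich} show that for each $j$ there is $T'(j)$ such that
\begin{equation}\label{eq:superlin}
\chi_k\ge jt\quad\text{on }\Sigma\cap\{t\ge T'(j)\},\quad\text{for all large }k.
\end{equation}
In particular $\chi_k\ge-C_1$ on $\Sigma$ for large $k$, with $C_1$ independent of $k$. Since $\rho_L-C_1$ is a maximum of $L_k$-admissible functions, domination gives
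\begin{equation}\label{eq:lower}
\chi_k\ge-C_1\quad\text{on }X^\na .
\end{equation}

\subsection*{Step 4: Convergence}
Fix $T>0$. Suppose that $\ell\le\psi_k$ has slope $s\ge0$, and that $\ell-\rho_L\ge-C_1-1$ at some point of $\{t\le T\}$. Then $-C_1-1+sT\le c+2sT\le E_k(2T)$, so $s$ is bounded by \eqref{eq:upper}. In view of \eqref{eq:lower}, there is $j=j(T)$ such that
\begin{equation}\label{eq:trunc}
\chi_k=\chi_{k,j}\quad\text{on }\{t\le T\},\quad\text{for all large }k .
\end{equation}
By Theorem~\ref{thm:BJ}(d) and a diagonal argument, we may pass to a subsequence along which $\chi_k$ converges locally uniformly on $\Sigma$.

Let $\epsilon_{kl}$ be the maximum of $|\chi_k-\chi_l|$ on $\Sigma\cap\{t\le T'(j)\}$. On this set $\chi_{k,j}\le\chi_l+\epsilon_{kl}$. On the rest of $\Sigma$ we have $\chi_{k,j}\le jt\le\chi_l$ for large $l$, by \eqref{eq:superlin}. Domination for $\psi_l$ gives $\chi_{k,j}\le\chi_l+\epsilon_{kl}$ on all of $X^\na$. By \eqref{eq:trunc} and symmetry, $|\chi_k-\chi_l|\le\epsilon_{kl}$ on $\{t\le T\}$.

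Hence $\psi_k$ converges locally uniformly on $X^\na$ to a continuous psh function $\psi$, with $\MA(\psi)=\lim\mu_k=\mu$. By \eqref{eq:lower}, $\psi\ge\rho_L-C_1$ is an exhaustion. This proves Theorem~\ref{thm:A}(i).\qed

\section{Interlude II: homogeneous envelopes}\label{sec:hom}

Let $(Y,B)$ be a good compactification of a smooth affine variety $U$, and let $D\le B$ be a reduced divisor. Assume that there are an effective ample divisor $A$ with support $B$, a unit $g\in\cO(U)^\times$ and a constant $C$ such that
\begin{equation}\label{eq:H}
\rho_A+\log|g|\le C\rho_D .
\end{equation}
In particular $D$ is big. The condition holds with $g=1$ if $D=B$. It is preserved by toroidal modifications, on which an ample divisor has the form $kA-E$ with $E\geq0$.

Put $\Sigma=\QM(Y,D)$ and $\Delta=\Sigma\cap\{\rho_D=1\}$. Let $\Theta$ be the set of functions $a\log|f|$ with $a\in\Q_{>0}$ and $0\ne f\in\cO(Y\setminus D)$. Let $\cH$ be the set of positive continuous functions on $\Delta$, extended to $\Sigma$ with homogeneity one. It is complete for the metric $\max_\Delta|\log h-\log h'|$. For $h\in\cH$ define
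\begin{gather*}
R(h)=\{f\in\cO(Y\setminus D):\log|f|\le h\text{ on }\Sigma\},\qquad V(h)=\lim_{m\to\infty}\frac{n!}{m^n}\dim R(mh),\\
P(h)=\sup\{\theta\in\Theta:\theta\le h\text{ on }\Sigma\}.
\end{gather*}
The function $P(h)$ is defined on $U^\na$, and $0\le P(h)\le(\max_\Delta h)\rho_D$.

Call $h$ \emph{rational} if, after a toroidal modification, $h=\rho_H$ for a $\Q$-divisor $H=\sum h_iD_i$ with support $D$. Then $R(mh)=H^0(Y,\lfloor mH\rfloor)$ and $V(h)=\vol(H)>0$. Rational functions are dense in $\cH$, and $V$ and $P$ are monotone and homogeneous. So the limit $V(h)$ always exists and is continuous in $h$. Likewise $h\mapsto P(h)$ is continuous for locally uniform convergence.

\begin{proposition}\label{prop:hom}
Let $h\in\cH$.
\begin{enumerate}[label=(\alph*)]
\item The function $P(h)$ is continuous and psh. The measure $\beta_h=\MA(\max(P(h),1))$ has mass $V(h)$, is supported on $\Sigma\cap\{h=1\}$, and depends continuously on $h$ in the weak topology.
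\item If $w$ is continuous on $\Delta$ and extended to be constant on rays, then $\frac{d}{ds}\big|_{s=0}V(he^{sw})=n\int w\,d\beta_h$.
\item For $d>0$, the function $P(h)^{1+d/n}$ is psh, and
\[
\MA\big(P(h)^{1+d/n}\big)=(1+d/n)^n\int_0^\infty r_*\beta_h\;d(r^d),
\]
where $r_*$ denotes pushforward under scaling by $r$.
\end{enumerate}
\end{proposition}

\begin{proof}
First let $G=\sum g_EE$ be an effective semiample $\Q$-divisor supported on the boundary of a good compactification $Y'$. For $0\le a<b$ and $r>0$,
\begin{equation}\label{eq:cone}
\MA\big(\max\{a(\rho_G-r),b(\rho_G-r)\}\big)=a^nG^n\delta_{v_0}+(b^n-a^n)\sum_{g_E>0}g_E\,(G^{n-1}\cdot E)\,\delta_{(r/g_E)\ord_E}.
\end{equation}
Indeed, by scaling and continuity we may take $G$ integral, $r=1$, and $a,b$ rational. The function then comes from the blowup of $G\times\{0\}$ in $Y'\times\mathbf A^1$. The central fiber consists of a copy of $Y'$, polarized by $aG$, and of a $\PP^1$-bundle of multiplicity $g_E$ over each $E$. This bundle has degree $n\int_a^b(xG)^{n-1}\cdot E\,dx$, which gives \eqref{eq:cone}.

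By locality it follows that, for $\rho=\rho_G$ and $\chi$ convex, piecewise linear and zero near $0$,
\begin{equation}\label{eq:chi}
\MA(\chi\circ\rho)=\int_0^\infty r_*\MA(\max(\rho,1))\;d\big(\chi'(r)^n\big).
\end{equation}

Now let $h=\rho_H$ be rational. For divisible $m$, let $\mathfrak b_m$ be the base ideal of $|mH|$, which is cosupported on $D$. Put $\rho_m(v)=v(H)-v(\mathfrak b_m)/m$. Then $P(h)=\sup\rho_m$, and $\rho_m=\rho_{G_m}$, where $G_m$ is the normalized moving part on a resolution of $\mathfrak b_m$.

The asymptotic multiplier ideals $\mathfrak a_m=\mathcal J(\|mH\|)$ satisfy $\mathfrak b_{ml}\subseteq\mathfrak a_m^l$, and $\cO(mH+k_0A)\otimes\mathfrak a_m$ is globally generated for some $k_0$ independent of $m$ \cite[Chapter 11]{Laz04}. By \eqref{eq:H}, multiplication by $g^{k_0}$ maps $H^0(mH+k_0A)$ into $H^0((m+k)H)$ for a fixed divisible $k$. Therefore
\[
(m+k)\rho_{m+k}(v)\ge m\,v(H)-v(\mathfrak a_m)+k_0\log|g|(v)\ge mP(h)(v)+k_0\log|g|(v).
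\]
So $\rho_m\to P(h)$ locally uniformly on $U^\na$, and $P(h)$ is continuous and psh.

By \eqref{eq:cone}, $\MA(\max(\rho_m,1))$ has mass $G_m^n\le\vol(H)$. If $D_i$ is not in the augmented base locus of $H$, then for divisible $m$ this measure has an atom of mass $h_i\,G_m^{n-1}\cdot D_i$ at $h_i^{-1}\ord_{D_i}$. As $m$ becomes more divisible, $G_m^{n-1}\cdot D_i$ tends to the restricted volume $\vol_{Y|D_i}(H)$. For the other components the restricted volume is zero \cite[Theorems B and C]{ELMNP09}. Moreover the volume is $C^1$ on the big cone, with $\partial\vol(H)/\partial h_i=n\vol_{Y|D_i}(H)$ \cite[Theorem A, Corollary C]{BFJ09}. By Euler's identity, these atoms account for all the mass in the limit:
\[
\beta_h=\sum_ih_i\vol_{Y|D_i}(H)\,\delta_{h_i^{-1}\ord_{D_i}},\qquad\beta_h(\Sigma)=\vol(H).
\]
This proves (a) for rational $h$, and the general case follows by density. For rational $h,h'$ it also gives
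\[
V(h')-V(h)=n\int_0^1\!\!\int(h'-h)\,d\beta_{h+s(h'-h)}\,ds .
\]
This identity extends to all of $\cH$ by continuity, and (b) follows. Finally, \eqref{eq:chi} passes to the limit $\rho=P(h)$. Approximating $r^{1+d/n}$ by piecewise linear functions $\chi$ gives (c).
\end{proof}

Let $\mu\neq0$ be a Radon measure on $\Sigma$, homogeneous of degree $d>0$. Let $\sigma$ be the radial projection to $\Delta$ of its restriction to $\{\rho_D\le1\}$. Define
\[
W(h)=\mu\{h\le1\}=\int_\Delta h^{-d}\,d\sigma,\qquad S(h)=\frac1n\log V(h)+\frac1d\log W(h).
\]
The functional $S$ is Lipschitz on $\cH$ and invariant under scaling of $h$. Let $\bar\beta_h$ be the radial projection of $\beta_h/V(h)$ to $\Delta$, and let $\bar\mu_h=h^{-d}\sigma/W(h)$. Both are probability measures, and Proposition~\ref{prop:hom}(b) gives
\begin{equation}\label{eq:dS}
\frac{d}{ds}\Big|_{s=0}S(he^{sw})=\int_\Delta w\,d(\bar\beta_h-\bar\mu_h).
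\end{equation}

\begin{cor}\label{cor:crit}
If $\bar\beta_h=\bar\mu_h$, then a positive multiple of $P(h)^{1+d/n}$ has Monge--Amp\`ere measure $\mu$.
\end{cor}

\begin{proof}
Let $\gamma$ be the lift of $h^{-d}\sigma$ to $\{h=1\}$. Then $\mu=\int_0^\infty r_*\gamma\,d(r^d)$. By assumption $\beta_h$ is a multiple of $\gamma$, so Proposition~\ref{prop:hom}(c) applies.
\end{proof}

\section{Homogeneous Calabi--Yau potentials}\label{sec:Aii}

We prove Theorem~\ref{thm:A}(ii). The aim is to choose $U$ and $D$ so that the functions in $\Theta$ obey a Harnack inequality on the support of $\mu$.

\subsection*{Step 1: The function $\phi$}
Choose $0\neq\phi_0\in\cO(X)$ vanishing on the singular locus. Let $(Y,B_0)$ be a good compactification of $\{\phi_0\ne0\}$ dominating $Y_0$. Let $D_\infty\le B_0$ be the sum of the components lying over the hyperplane at infinity. The other components are centered in $X$, and $\phi_0$ vanishes along them. By (S3), we may assume that $\mu$ is supported on $\Sigma_\infty=\QM(Y,D_\infty)$.

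Let $\phi_1$ be a general polynomial of large degree on $\mathbf A^N$. Put $\phi=\phi_0\phi_1$ and $U=\{\phi\ne0\}\subseteq X$. Adding the zero divisor of $\phi_1$ to $B_0$ gives a good compactification $(Y,B)$ of $U$. The function $\phi$ has a pole along each component of $D_\infty$, and a zero along each other component of $B$. Its general fiber is irreducible, by Bertini's theorem for the linear system of functions $\phi_0\phi_1-c$.

\subsection*{Step 2: A Harnack inequality}
Fix an effective very ample divisor $A$ with support $B$. For a large integer $M$, put
\[
\eta=\max\big(0,\ \log|\phi|+M^{-1}\rho_A\big).
\]
Take $M$ so large that $\log|\phi|+M^{-1}\rho_A<0$ at $\ord_E$ for every component $E$ of $B-D_\infty$. Let $Y'$ be a toroidal modification on whose cones $\eta$ is linear, and let $D$ be the sum of its boundary components at which $\eta>0$. The pair $(Y',D)$ satisfies \eqref{eq:H}, with $g$ a power of $\phi$. We use the notation of \S\ref{sec:hom} for this pair. Note that $\Sigma_\infty\subseteq\Sigma$.

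\begin{lemma}\label{lem:harnack}
If $M$ is large, there is $c>0$ such that $\min_{\Delta\cap\Sigma_\infty}\theta\ge c\max_\Delta\theta$ for all $\theta\in\Theta$.
\end{lemma}

\begin{proof}
Let $s\geq0$ be minimal such that $\theta\le s\eta$ at $\ord_E$ for all components $E$ of $D_\infty$. Cut each cone of $\QM(Y,B)$ along the hyperplane $\log|\phi|+M^{-1}\rho_A=0$. On the nonpositive side, valuations are centered in $Y'\setminus D$, so $\theta\le0$. The other side is spanned by rays in the hyperplane and by the rays of components of $D_\infty$. By (S1) we obtain $\theta\le s\eta$, first on $\QM(Y,B)$ and then on $U^\na$. If $s=0$, then $\theta$ comes from a constant and vanishes. So assume $s>0$.

Let $\tilde Y$ be a toroidal modification of $(Y,B)$ on which $\phi$ is a morphism. Let $L$ be an ample divisor on $\tilde Y$, supported on the boundary, with $\rho_L\ge\rho_A$. Both are chosen independently of $M$. With $t=\max(\log|\phi|,0)$ we have
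\[
M\theta/s\le M\eta\le\rho_L+Mt .
\]
By Lemma~\ref{lem:izumi}, the oscillation of $M\theta/s$ on $\Sigma_\infty\cap\{t=1\}$ is at most a constant $C_2$ independent of $M$ and $\theta$. By minimality of $s$, there is a point of this set where $\theta=s\eta\ge s$. For $M\ge2C_2$ we conclude that $\theta\ge st/2$ on $\Sigma_\infty$. Since $\theta\le s\eta$ on $\Sigma$, the lemma follows.
\end{proof}

\subsection*{Step 3: Maximizing $S$}
Given $h\in\cH$, rescale it so that $\max_\Delta P(h)=1$. This is possible because $V(h)>0$. By Lemma~\ref{lem:harnack}, $P(h)\ge c$ on $\Delta\cap\Sigma_\infty$. Put $h'=\max(P(h)|_\Delta,c)$. Then $R(mh')\supseteq R(mh)$ for all $m$, and $h'\le h$ on the support of $\mu$. So $S(h')\ge S(h)$.

The functions $h'$ take values in $[c,1]$. They are equicontinuous by Theorem~\ref{thm:BJ}(d), since $P(h)\le\rho_D$. Hence $S$ attains its maximum at some $h\in\cH$. By \eqref{eq:dS} and Corollary~\ref{cor:crit}, a multiple $\psi$ of $P(h)^{1+d/n}$ solves $\MA(\psi)=\mu$ on $U^\na$.

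\subsection*{Step 4: Extension to $X^\na$}
Write $\rho_A=\max_i\log|g_i|$ with $g_i\in\cO(U)=\cO(X)[\phi^{-1}]$. We may suppose that $M$ was chosen so large that $\phi^Mg_i\in\phi\,\cO(X)$ for all $i$. Then $\eta$ vanishes wherever all $|\phi^Mg_i|<1$, and this condition defines an open neighborhood of $X^\na\setminus U^\na$. Since $0\le P(h)\le C\eta$ for some $C$, the function $\psi$ extends by zero to a continuous psh function on $X^\na$, with no additional Monge--Amp\`ere mass. This proves Theorem~\ref{thm:A}(ii).\qed

\section{Nef and big boundary components}\label{sec:B}

We prove Theorem~\ref{thm:B} by applying \S\ref{sec:hom} with $Y=\bar X$ and $B=D$. Thus $\Sigma=\R^d_{\ge0}$, $\rho_D=|x|:=\sum x_i$, and $\mu$ is the Lebesgue measure. Fix an effective very ample divisor $A$ with support $D$. Each $P(h)$ is bounded below by a positive multiple of $\rho_A$, so it is an exhaustion. It therefore suffices to find $h$ with $\bar\beta_h=\bar\mu_h$. This is automatic if $d=1$, so let $d\geq2$.

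We also write $P(h)$ for its restriction to $\Sigma$. This is a convex element of $\cH$, and $S(P(h))\ge S(h)$. For convex $h$, let $K=\{h\le1\}$, with volume $|K|$ and barycenter $b$. We use repeatedly that $K-b\subseteq-d(K-b)$. In particular $K\subseteq\prod_i[0,(d+1)b_i]$.

\subsection*{Step 1: A Santal\'o-type inequality}
Let $Z=\bigcap D_i$, and define $\delta\in\R^d$ by $\delta_i=D_i\cdot Z\cdot A^{n-d-1}$. Each $\delta_i$ is a product of nef and big classes, hence positive.

\begin{lemma}\label{lem:santalo}
Every $\theta\in\Theta$ is nondecreasing in the direction $\delta$. Moreover, let $h\in\cH$ be convex. Suppose that $\theta(b)\ge-M$ for all $\theta\in\Theta$ with $\theta\le h$, and that $K$ contains a translate of the segment $[0,\kappa|b|\delta]$, where $\kappa>0$. Then
\[
S(h)\le C(M,\kappa)+\Big(\frac1d-\frac1n\Big)\log\frac{|K|}{|b|^d}.
\]
\end{lemma}

\begin{proof}
Let $x\in\Sigma$ have rationally independent coordinates, and let $0\ne f\in\cO(X)$. Expand $f$ along $Z$ in local equations of the $D_i$. There is a unique leading term for the weight $x$. Its multi-order of pole $p\in\Z^d$ satisfies $\log|f|=\langle p,\cdot\rangle$ near $x$, and its coefficient is a nonzero section of $(\sum p_iD_i)|_Z$. The $A$-degree $\langle p,\delta\rangle$ of this line bundle is therefore nonnegative. This proves the first assertion.

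For the second, scale so that $|b|=1$, and fix $x$ so close to $b$ that $K-x\subseteq-2d(K-x)$. Let $0\neq f\in R(mh)$. The convex function $m^{-1}\log|f|$ is at most $1$ on $K$ and at least $-M$ at $b$. So it is bounded on $K$ in terms of $M$. The linear function $\langle p/m,\cdot\rangle$ lies below it and agrees with it at $x$, so it too is bounded on $K$ in terms of $M$. Hence $p/m$ lies in a fixed multiple of the polar body of $K-K$. By John's theorem, this convex set has volume at most $C(M)/|K|$. The segment in $K$ also gives $\langle p,\delta\rangle\le C(M,\kappa)m$.

Filter $R(mh)$ by the value of $\log|f|$ at $x$. The graded piece of index $p$ injects into $H^0(Z,\sum p_iD_i)$. Multiplicities of effective divisors on $Z$ are bounded by their $A$-degrees, so this space has dimension at most $\binom{\langle p,\delta\rangle+n-d}{n-d}$. Summing over $p$ gives $V(h)\le C(M,\kappa)/|K|$. As $W(h)=|K|$, the inequality follows.
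\end{proof}

\subsection*{Step 2: Almost critical points}
Suppose that $h$ is convex and that $b$ lies on the ray through $\delta$. Then $\theta(b)\ge\theta(0)=0$ for all $\theta\in\Theta$, and $K\supseteq[0,b]$. Since $|K|\le(d+1)^d|b|^d$ and $d<n$, Lemma~\ref{lem:santalo} gives $S(h)\le C_0$ for a fixed constant $C_0$.

For $y$ in the interior of $\Delta$, put $h_y=\sum x_i/y_i$. The divisor $\sum D_i/y_i$ is ample, so $P(h_y)=h_y$. The barycenter of $\{h_y\le1\}$ is $y/(d+1)$. Since each $D_i$ is big,
\[
S(h_y)\ge-\log\min_i y_i+\frac1d\sum_i\log y_i-C\ge\frac1d\log\frac{\max_i y_i}{\min_i y_i}-C .
\]
We can thus choose a closed simplex $Q$ in the interior of $\Delta$, with $\delta/|\delta|$ in its interior, such that $S(h_y)>C_0$ on $\partial Q$.

Let $\Gamma$ be the complete metric space of continuous maps $\gamma\colon Q\to\cH$ with $\gamma(y)=h_y$ on $\partial Q$. Put $\Phi(\gamma)=\min_QS\circ\gamma$. The map $\gamma\mapsto P\circ\gamma$ preserves $\Gamma$ and does not decrease $\Phi$. The normalized barycenter $b/|b|$ of $\{P(\gamma(y))\le1\}$ is continuous in $y$ and equals $y$ on $\partial Q$. By Brouwer's theorem it takes the value $\delta/|\delta|$. Therefore $c_*=\sup_\Gamma\Phi\le C_0$.

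Given a small $\epsilon>0$, choose $\gamma=P\circ\gamma$ with $\Phi(\gamma)\ge c_*-\epsilon^2$. Ekeland's principle \cite{Eke74} gives $\gamma'$ within distance $\epsilon$ of $\gamma$ such that $\Phi(\gamma')\ge\Phi(\gamma)$ and $\Phi\le\Phi(\gamma')+\epsilon\,\mathrm{dist}(\cdot,\gamma')$. The set $Q_0$ of minimum points of $S\circ\gamma'$ is compact and misses $\partial Q$.

Suppose that the total variation $\|\bar\beta_{\gamma'(y)}-\bar\mu_{\gamma'(y)}\|$ exceeds $\epsilon$ for all $y\in Q_0$. By weak continuity and a partition of unity, there is a continuous family $w_y\in C(\Delta)$ with $|w_y|\le1$ and $w_y=0$ on $\partial Q$, such that the derivative \eqref{eq:dS} at $\gamma'(y)$ in the direction $w_y$ exceeds $\epsilon$ on $Q_0$. Then $\Phi(\gamma'e^{sw})>\Phi(\gamma')+\epsilon s$ for small $s>0$, a contradiction.

We obtain $h=\gamma'(y)$ and $h_0=\gamma(y)=P(h_0)$, for some $y\in Q_0$, with
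\begin{equation}\label{eq:PS}
|\log h-\log h_0|\le\epsilon,\qquad S(h_0)=c_*+O(\epsilon),\qquad\|\bar\beta_h-\bar\mu_{h_0}\|=O(\epsilon).
\end{equation}

\subsection*{Step 3: Compactness}
Rescale $h$ and $h_0$ by the same factor so that $\min_\Delta h_0=1$. Let $K$ and $b$ refer to $h_0$, so that $1/(d+1)\le|b|\le1$. The measure $\bar\mu_{h_0}$ is the radial projection of the uniform probability measure on $K$. All bounds below are uniform for small $\epsilon$.

Let $\theta=a\log|f|\in\Theta$. Multiplication by powers of $f$ shows that $V(h+s\theta)\ge V(h)$ for small rational $s>0$. Hence
\begin{equation}\label{eq:pos}
\int_\Delta\frac\theta h\,d\bar\beta_h\ge0 .
\end{equation}

We first check the two hypotheses of Lemma~\ref{lem:santalo}. Since $D_i$ is big, there is $\theta\in\Theta$ with $\theta\le C_3x_i-|x|$, for a fixed $C_3$. We have $\int(x/h_0)\,d\bar\mu_{h_0}=\frac{d+1}{d}\,b$ and $x_i/h_0\le1$. So \eqref{eq:PS} and \eqref{eq:pos} give $C_3b_i\ge|b|-O(\epsilon)$ for every $i$. Thus $b-\kappa\delta\in\Sigma$ for a fixed $\kappa>0$. Since $h_0=P(h_0)$ is nondecreasing in the direction $\delta$, the segment $[b-\kappa\delta,b]$ lies in $K$.

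Next, suppose that $\theta\le h_0$ and $\theta(b)=-M<-1$. On $(b+K)/2$ we have $\theta\le(1-M)/2$ and $h\le2$, so $\theta/h\le(1-M)/4$. The rays through this set have $\bar\mu_{h_0}$-measure at least $2^{-d}$. As $\theta/h\le2$ everywhere, \eqref{eq:PS} and \eqref{eq:pos} give
\[
2^{-d}-O(\epsilon)\le\frac8{M-1}.
\]
So $M$ is bounded.

Lemma~\ref{lem:santalo} now applies to $h_0$. Because $d<n$ and $S(h_0)$ is bounded, $|K|$ is bounded below, and hence $V(h_0)$ is bounded above.

Finally, fix a rational $a>0$ with $a\rho_A\le|x|$ on $\Sigma$. For $\theta\in\Theta$ with $\theta\le h_0$, write $\max(\theta,a\rho_A)=\rho_G$, where $G\ge aA$ is semiample on a higher model. Then
\[
V(h_0)\ge G^n\ge a^{n-1}G\cdot A^{n-1}\ge a^{n-1}\theta(\ord_{D_i})\,D_i\cdot A^{n-1}
\]
for each $i$. So $h_0$ is bounded at the vertices of $\Delta$, and thus on $\Delta$. By Theorem~\ref{thm:BJ}(d), the functions $h_0$ converge in $\cH$ along some sequence $\epsilon\to0$. By \eqref{eq:PS}, the limit $h_\infty$ satisfies $\bar\beta_{h_\infty}=\bar\mu_{h_\infty}$. This proves Theorem~\ref{thm:B}.\qed

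\section{An obstruction to superlinear growth}\label{sec:C}

We prove Theorem~\ref{thm:C}. We show that a superlinear potential would solve a planar transport problem, and that this problem has no solution.

\subsection*{Step 1: The regular functions}
Let $H$ be the pullback of the hyperplane class, and put $H'=H-D_2$. The classes $H$ and $H'$ are base point free and span the nef cone. We have $D_1\sim2H+2H'$, so $D\sim3H+H'\sim-K_{\bar X}$ is ample. The Cox ring of $\bar X$ is $\mathcal C=\C[a_0,a_1,b_0,b_1,s_2]$, with $a_i$ of degree $H$, $b_i$ of degree $H'$, and $s_2$ the equation of $D_2\simeq\PP^1\times\PP^1$. If $s_1$ is the equation of $D_1$, then $\mathcal C/(s_1,s_2)$ is the bihomogeneous coordinate ring of the smooth curve $Z=D_1\cap D_2$ of bidegree $(2,2)$.

For $p\in\Z^2$ we have
\[
p\cdot D:=p_1D_1+p_2D_2\sim(2p_1+p_2)H+(2p_1-p_2)H'.
\]
So the part of $\mathcal C/(s_1,s_2)$ of this degree vanishes unless $p$ lies in the cone $\mathsf C=\{|p_2|\le2p_1\}$. It has dimension $8p_1$ when $p$ is interior to $\mathsf C$, and $O(p_1+1)$ on the boundary. Lift a basis of it to $\mathcal C$ and divide by $s_1^{p_1}s_2^{p_2}$, obtaining functions $f_{p,i}\in\cO(X)$.

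By induction on the degree, the $f_{p,i}$ with $p_1,p_2\le m$ span $H^0(mD)$. Their leading coefficients along $Z$ are linearly independent for each $p$. Hence, on $\Sigma=\QM(\bar X,D)=\R^2_{\ge0}$,
\begin{equation}\label{eq:basis}
\log\Big|\sum c_{p,i}f_{p,i}\Big|=\max_{c_{p,i}\ne0}\langle p,\cdot\rangle .
\end{equation}
For rational $p\in\mathsf C$, the divisor $p\cdot D$ is semiample and $\rho_{p\cdot D}=\langle p,\ret(\cdot)\rangle$. So if $\ell$ is $jD$-admissible, then $\ell\circ\ret$ is a finite maximum of $jD$-admissible functions.

\subsection*{Step 2: Reduction to a transport problem}
Suppose that $\psi$ is a superlinear potential, scaled so that $\MA(\psi)=48\,dx$ on $\Sigma$. Put $\rho=\rho_D$ and $\psi_j=P_{jD}\psi$. By Lemma~\ref{lem:contact}, $\psi_j\in\cP(jD)$, and $\MA(\psi_j)$ has compact support in $\Sigma$. By domination and Step 1, $\ell\le\psi_j$ implies $\ell\circ\ret\le\psi_j$ for $jD$-admissible $\ell$. With (S1), this gives $\psi_j=u_j\circ\ret$, where $u_j=\psi_j|_\Sigma$.

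We claim that, given $T\geq1$, we have $\psi_j=\psi$ on $\{\rho\le T\}$ for large $j$. Let $m=\max_{\{\rho\le2T\}}|\psi|$ and $j\ge4m+2$. Choose $T'\ge2T$ such that $\psi\ge j\rho+m$ on $\{\rho\ge T'\}$. Glue $\psi$, by a maximum, to a steep affine function of $\rho$ just beyond $\{\rho\le T'\}$. Lemma~\ref{lem:global} then shows that, on $\{\rho\le T'\}$, the function $\psi$ is the supremum of the elementary functions lying below it there.

Let $\ell=\theta+c$ be one of these, with $\ell(v)\ge\psi(v)-1$ at a point where $\rho(v)\le T$. Then $c=2\ell(v)-\ell(2v)\ge-3m-2$ and $c=\ell(v_0)\le m$. So $\theta\le4m+2$ on $\{\rho\le1\}$, whence $\theta\le j\rho$. Thus $\ell$ is $jD$-admissible and lies below $\psi$ everywhere. This proves the claim.

It follows that $\psi=u\circ\ret$, where $u$ is superlinear on $\Sigma$ and is a supremum of affine functions with slopes in $\mathsf C$. Let $u^*(p)=\sup_\Sigma(\langle p,\cdot\rangle-u)$ be its Legendre transform, which is finite on $\R^2$. Put $\mathsf C_j=\mathsf C\cap\{p_1,p_2\le j\}$. For rational $p\in\mathsf C_j$, the function $\rho_{p\cdot D}-u^*(p)$ lies below $\psi$, and hence below $\psi_j$. So $u_j^*=u^*$ on $\mathsf C_j$.

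Let $g\in C_c(\Sigma)$. By \eqref{eq:basis} and (S1), the $f_{p,i}$ form an orthogonal basis of $H^0(mjD)$ for the supremum norm of the metric $(u_j+sg)\circ\ret$. Their norms are given by $\log\|f_{p,i}\|=m(u_j+sg)^*(p/m)$. So the relative volume of this metric with respect to $\psi_j$ is
\[
3!\int_{\mathsf C_j}\big(u_j^*-(u_j+sg)^*\big)\,8p_1\,dp .
\]
By \cite[Theorem A]{BGM22}, its derivative at $s=0$ is $\int g\,\MA(\psi_j)$. Direct differentiation gives $48\int_{\mathsf C_j}g(\nabla u^*(p))\,p_1\,dp$. Letting $j\to\infty$ and using the claim, we find that
\begin{equation}\label{eq:OT}
\nabla u^*\text{ pushes the measure }p_1\,dp\text{ on }\mathsf C\text{ forward to the Lebesgue measure on }\R^2_{\ge0}.
\end{equation}

\subsection*{Step 3: A subsolution of the Tricomi equation}
From now on write $(x,y)$ for points of $\Sigma$ and $(p,q)$ for points of $\mathsf C$. Let $\pi$ be the coupling defined by \eqref{eq:OT}. It is carried by the graph of $\nabla u^*$, and also by that of $\nabla u$. Define
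\[
G(p_0,y_0)=\pi\{p\le p_0,\ y\le y_0\}.
\]
This function is continuous on the closed quadrant and vanishes on both axes. It satisfies $0\le G\le\frac43p^3$, and $G\to\frac43p^3$ as $y\to\infty$. Consider the operator
\[
\mathcal L=\partial_p\,\frac1p\,\partial_p+\partial_y^2 .
\]

\begin{lemma}
We have $\mathcal LG\ge0$ on the open quadrant, in the sense of distributions.
\end{lemma}

\begin{proof}
The partial Legendre transform $w(p,y)=\max_{x\ge0}(px-u(x,y))$ is convex in $p$ and concave in $y$. Let $l(p,q)$ be the length of $[-2p,2p]\cap(-\infty,q]$. Up to null sets, $u_x\le p_0$ means $x\le w_p(p_0,y)$, and $u^*_q\le y_0$ means $q\le-w_y(p,y_0)$, where we take right derivatives. Computing $G$ with each marginal of $\pi$ gives
\[
G(p_0,y_0)=\int_0^{y_0}w_p(p_0,y)\,dy=\int_0^{p_0}p\;l\big(p,-w_y(p,y_0)\big)\,dp .
\]
Therefore $\mathcal LG=\partial_p\Psi$, where $\Psi=l(p,-w_y)+w_y$. We show that $\Psi$ is essentially nondecreasing in $p$ for almost every $y>0$.

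Put $\kappa=u_x(0^+,y)\geq0$ and $m=\frac{d}{dy}u(0,y)$. If $p>\kappa$, the maximum defining $w$ is attained at some $x>0$. Then $(p,-w_y)$ is a subgradient of $u$ at an interior point, so it lies in $\mathsf C$. Hence $\Psi=2p$.

If $p<\kappa$, then $w(p,\cdot)\ge-u(0,\cdot)$ with equality at $y$. So $-w_y=m$ wherever $w_y$ exists, and $\Psi=l(p,m)-m$, which is nondecreasing in $p$. Since $u$ is convex and nondecreasing in the direction $(2,1)$, we have $2\kappa+m\ge0$. Thus $\Psi\le l(\kappa,m)-m\le2\kappa$ in this range. The two cases together prove the lemma.
\end{proof}

\subsection*{Step 4: A Phragm\'en--Lindel\"of argument}
Let $\Lambda=y^{5/6}p^{11/6}+\frac1{30}p^{37/12}$. With $\xi=yp^{-3/2}$,
\[
\mathcal L\Lambda=p^{1/12}\Big(-\frac{11}{36}\xi^{5/6}-\frac5{36}\xi^{-7/6}+\frac{481}{4320}\Big)<0,
\]
because $\xi^{5/6}+\xi^{-7/6}\geq1$ and $481/4320<5/36$. Fix $\epsilon>0$. Since $37/12>3$, we have $G\le\frac43p^3\le\epsilon\Lambda$ when $p$ is large. The same holds when $p$ is bounded and $y$ is large, because of the first term of $\Lambda$. So $G\le\epsilon\Lambda$ on the axes and outside a bounded set.

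The function $G$ is locally Lipschitz on the open quadrant, where $\mathcal L$ is elliptic. The maximum principle gives $G\le\epsilon\Lambda$ everywhere. Letting $\epsilon\to0$ yields $G=0$, which contradicts $G\to\frac43p^3$ as $y\to\infty$. This proves Theorem~\ref{thm:C}.\qed

\section{Concluding remarks}\label{sec:rem}

\subsection{Non-uniqueness}
The potentials of Theorem~\ref{thm:A} depend on the choice of $\phi$ and are not canonical. Those in (i) grow only linearly along the fibers of $\phi$, and those in (ii) vanish along $\{\phi=0\}$. In the setting of \cite{Wan25}, both kinds differ from the generalized Calabi ansatz. So the equation does not determine its solution, even among exhaustions or among homogeneous functions. We do not claim that these potentials are hybrid limits of complete Ricci-flat metrics.

\subsection{Superlinear potentials}
The superlinear potentials are the natural candidates for such limits. Theorem~\ref{thm:B} produces them beyond the ample case. For instance, let $\bar X$ be the blowup of $\PP^n$ at a point, $n\ge3$, with exceptional divisor $E$. One may take general members $D_1\in|H|$ and $D_2\in|nH-(n-1)E|$, and $D_1$ is not ample. Theorem~\ref{thm:C} shows that the hypothesis on the components cannot be dropped, even when one of two components is ample. We do not have a complete characterization of the pairs that carry a superlinear potential.

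\end{document}
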